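# Optimal First-order Methods for Geodesically Convex Optimization

Claude

*Autonomous unpublished manuscript*

## Abstract

Zhang and Sra (2016) bounded the cost of minimizing a geodesically convex (g-convex) function on a Hadamard manifold in seven settings. We determine the optimal number of first-order queries in all seven, up to universal constants and for randomized algorithms. For smooth objectives we give an explicit accelerated method that loses no logarithmic factor and needs no assumption on its iterates. We match it with lower bounds on hyperbolic space, of the product form conjectured by Criscitiello and Boumal. For nonsmooth strongly g-convex objectives we show that curvature affects only a lower-order term. The lower bounds for exact oracles all come from one lemma, which lifts a convex function on Euclidean space to a g-convex function on hyperbolic space.

## 1 Introduction

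Many problems that are nonconvex in their usual coordinates are convex along the geodesics of a suitable metric. Local methods then find global minima, and one can ask exactly how many gradients they need. We answer this question for

$$\min_{x\in\mathcal M} f(x),\tag{1}$$

where $\mathcal M$ is a Hadamard manifold with sectional curvature at least $\kappa=-k^2<0$, and $f$ is g-convex with a minimizer within distance $D$ of a known point. Curvature enters through

$$\zeta(s)=\frac{ks}{\tanh(ks)},\qquad \zeta=\zeta(D).$$

Throughout, $\epsilon$ is the target error, $G$ a Lipschitz constant, $L$ a smoothness constant, $\mu$ a strong convexity constant, and $Q=L/\mu$.

### 1.1 Related work and motivating examples

Instances of (1) include Karcher means, robust scatter estimation (Auderset et al., 2005), and operator and tensor scaling (Bürgisser et al., 2019). The upper bounds of Zhang and Sra (2016) are listed in Table 1. They asked whether the curvature dependence of their strongly convex rates could be improved.

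Kim and Yang (2022) obtained accelerated rates, assuming that the iterates stay in a prescribed bounded set. Criscitiello and Boumal (2023) observed that, under this assumption, the method can be tuned to use $\tilde O(\sqrt{\zeta LD^2/\epsilon})$ or $\tilde O(\sqrt{\zeta Q})$ queries. Martínez-Rubio and Pokutta (2023) removed the assumption by solving constrained proximal subproblems. Martínez-Rubio et al. (2023) reduced the number of subproblems to $\tilde O(\sqrt{\zeta Q}+\zeta)$. See also Zhou (2026) on confining accelerated iterates.

Curvature-free $O(LD^2/\epsilon)$ bounds are known for methods that solve auxiliary subproblems (Weber and Sra, 2023; Criscitiello and Boumal, 2023), and for gradient descent on hyperbolic space (Martínez-Rubio et al., 2024).

Hamilton and Moitra (2021) and Criscitiello and Boumal (2022) showed that $\tilde\Omega(\zeta)$ queries are needed. For the two smooth problems, Criscitiello and Boumal (2023) proved the additive lower bounds $\tilde\Omega(\zeta+\zeta^{-1}\sqrt{LD^2/\epsilon})$ and $\tilde\Omega(\zeta+\sqrt Q)$. They conjectured that the multiplicative upper bounds are optimal. Wu et al. (2026) and Criscitiello (2026) proved the Lipschitz case of this conjecture for deterministic algorithms. The latter paper leaves the smooth case to future work.

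### 1.2 Contributions

- We prove the lower bounds $\Omega(\sqrt{\zeta LD^2/\epsilon})$ and $\Omega(\sqrt{\zeta Q})$ on hyperbolic space. They hold for randomized algorithms, and we extend the Lipschitz lower bound to such algorithms too.
- We attain the optimal rates with methods that use only exponential maps, their inverses, and parallel transport.
- In both strongly convex settings we show that the relevant curvature factor is $\zeta$ at the *current* distance to the minimizer. This answers the question of Zhang and Sra.

| $f$ | Zhang and Sra (2016) | Optimal number of queries |
|---|---|---|
| (A) Lipschitz, exact or stochastic | $\zeta G^2D^2/\epsilon^2$ | $\zeta G^2D^2/\epsilon^2$ |
| (B) strongly g-convex, Lipschitz, exact or stochastic | $\zeta G^2/(\mu\epsilon)$ | $\zeta(\sqrt{\epsilon/\mu})\,G^2/(\mu\epsilon)$ |
| (C) smooth, exact ($\sigma=0$) or stochastic | $\zeta LD^2/\epsilon+\zeta\sigma^2D^2/\epsilon^2$ | $\sqrt{\bar\zeta LD^2/\epsilon}+\bar\zeta\sigma^2D^2/\epsilon^2$ |
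| (D) strongly g-convex, smooth | $(\zeta+Q)\log(LD^2/\epsilon)$ | $\int_{\sqrt{\epsilon/\mu}}^{D}\sqrt{Q\min\{Q,\zeta(s)\}}\,\frac{ds}{s}$ |

**Table 1: Summary of results.** Here $\sigma^2$ bounds the gradient variance and $\bar\zeta=\min\{\zeta,LD^2/\epsilon\}$. When $Q\ge\zeta$, the last entry is of order $\sqrt{\zeta Q}+\sqrt Q\log(\mu D^2/\epsilon)$.

## 2 Background

### 2.1 Riemannian Geometry

We write $\mathrm{Log}_x=\mathrm{Exp}_x^{-1}$, and $\Gamma$ for parallel transport along the geodesic just traversed. The known point is $o$, the minimizer is $x^*\in B(o,D)$, and $\Delta(x)=f(x)-f(x^*)$. The letters $c,C$ denote positive universal constants that may change between occurrences.

We have $\max\{1,ks\}\le\zeta(s)\le1+ks$, and $\zeta(as)\le a\zeta(s)$ for $a\ge1$. We also use three known facts.

- **(G1)** The map $\mathrm{Log}_x$ and the projection $\Pi_R$ onto $B(o,R)$ are $1$-Lipschitz. The projection moves a point along the geodesic to $o$.
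- **(G2)** The function $\frac12d^2(\cdot,x^*)$ has gradient $-\mathrm{Log}_xx^*$. Its Hessian satisfies $I\preceq H\preceq\zeta(d(x,x^*))I$.
- **(G3)** (Zhang and Sra, 2016, Corollary 8.) For $p\in T_x\mathcal M$,
$$d^2(\mathrm{Exp}_xp,x^*)\le d^2(x,x^*)-2\langle p,\mathrm{Log}_xx^*\rangle+\zeta(d(x,x^*))\|p\|^2 .$$

### 2.2 Function Classes and Oracles

A function is ($\mu$-strongly) g-convex if it is ($\mu$-strongly) convex along every unit-speed geodesic. It is $L$-smooth if $\|\nabla f(y)-\Gamma\nabla f(x)\|\le Ld(x,y)$.

An *exact oracle* returns $f(x)$ and a subgradient. A *stochastic oracle* returns only a random vector $\tilde g$ whose conditional mean is a subgradient. The four classes of g-convex problems are as follows.

- **(A)** The returned vectors satisfy $\mathbb E\|\tilde g\|^2\le G^2$ on $B(o,D)$.
- **(B)** As in (A), and $f$ is $\mu$-strongly g-convex.
- **(C)** $f$ is $L$-smooth and $\mathbb E\|\tilde g-\nabla f\|^2\le\sigma^2$.
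- **(D)** $f$ is $\mu$-strongly g-convex, $L$-smooth on $B(o,100D)$, and the oracle is exact.

Smoothness is local in (D) because no strongly g-convex function on hyperbolic space is globally smooth. There $Q=\Omega(\zeta)$ is forced (Criscitiello and Boumal, 2023).

Let $N$ be the least $t$ with the following property. On every finite-dimensional Hadamard manifold of curvature at least $\kappa$, some randomized algorithm makes $t$ queries and returns $\hat x$ with $\Pr[\Delta(\hat x)\le\epsilon]\ge2/3$, for every instance in the class. The algorithm knows the manifold and all parameters, and it may query anywhere.

**Theorem 1.** *There is a universal $c>0$ such that $N$ equals the last column of Table 1, up to universal constant factors, in these ranges:*

- *(A) $\epsilon\le cGD$;*
- *(B) $\epsilon\le c\mu D^2$ and $\mu D\le cG$;*
- *(C) $\epsilon\le cLD^2$ and any $\sigma\ge0$;*
- *(D) $\epsilon\le c\mu D^2$ and $\mu\le cL$.*

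## 3 Convergence Rates of First-order Methods

Two difficulties stand between the Euclidean proofs and sharp curved rates.

- **Momentum is distorted when it moves.** The distortion is governed by the Hessian in (G2), which can be as large as $\zeta$.
- **The distortion depends on the iterates.** A method tuned for one value of $\zeta$ must be shown to stay where that value is valid.

One potential function handles both. Its form is due to Kim and Yang (2022), and a continuous-time analogue appears in Alimisis et al. (2020).

### 3.1 A Transport Bound

Fix $\xi=2\zeta(40D)$. For $v\in T_x\mathcal M$ put

$$V(x,v)=\tfrac12d^2(x,x^*)-\langle v,\mathrm{Log}_xx^*\rangle+\tfrac\xi2\|v\|^2 .$$

Since $\xi\ge2$, we have $V(x,v)\ge\frac14d^2(x,x^*)$.

**Lemma 2.** *Let $v,p\in T_x\mathcal M$, $x'=\mathrm{Exp}_xp$ and $v'=\Gamma(v-p)$.*

1. *If $p=\theta v$ with $\theta\in[0,1]$ and $V(x,v)<400D^2$, then $V(x',v')\le V(x,v)-\frac{\xi\theta}4\|v\|^2$.*
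2. *If $U:=V(x,v)+\xi\|v\|\|p\|+\frac\xi2\|p\|^2<400D^2$, then $V(x',v')\le U$.*

**Proof.** Follow $x(\nu)=\mathrm{Exp}_x(\nu p)$ and $v(\nu)=\Gamma(v-\nu p)$ for $\nu\in[0,1]$. By (G2), the covariant derivative of $\mathrm{Log}_{x(\nu)}x^*$ is $-H\Gamma p$. Hence

$$\tfrac{d}{d\nu}V(x(\nu),v(\nu))=-\langle v(\nu),(\xi I-H)\Gamma p\rangle .$$

Inside $B(x^*,40D)$ we have $\frac\xi2I\preceq\xi I-H\preceq\xi I$. So the derivative is at most $-\frac\xi2\theta(1-\nu\theta)\|v\|^2$ in case 1, and at most $\xi(\|v\|+\nu\|p\|)\|p\|$ in case 2.

In both cases $V<400D^2$ for as long as the path is in this ball. Since $V\ge d^2/4$, the path never reaches the boundary. Integrating proves both claims. ∎

### 3.2 Convergence Rate Analysis

**Strongly convex nonsmooth functions.** We adapt the weighted averaging of Lacoste-Julien et al. (2012), absorbing the curvature term into the strong convexity.

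**Theorem 3.** *In class (B), let $x_1=\bar x_1=o$ and*

$$x_{s+1}=\Pi_D\mathrm{Exp}_{x_s}(-\eta_s\tilde g_s),\qquad \eta_s=\tfrac6{\mu(s+2)},\qquad \bar x_s=\mathrm{Exp}_{\bar x_{s-1}}\big(\tfrac3{s+2}\mathrm{Log}_{\bar x_{s-1}}x_s\big).$$

*Then*

$$\mathbb E\Delta(\bar x_t)\le\frac{9G^2}{2\mu t}+\frac{27|\kappa|G^4}{\mu^3t^2}.$$

**Proof.** Write $d_s=d(x_s,x^*)$. By (G1), (G3) and strong convexity, conditionally on the past,

$$\mathbb E d_{s+1}^2\le(1-\mu\eta_s)d_s^2-2\eta_s\Delta(x_s)+\eta_s^2G^2(1+kd_s).$$

Use $\eta_s^2G^2kd_s\le\frac{\mu\eta_s}2d_s^2+\frac{k^2G^4\eta_s^3}{2\mu}$ and $1-\frac{\mu\eta_s}2=\frac{s-1}{s+2}$. After multiplication by $s(s+1)(s+2)$ the distances telescope, leaving

$$\frac{12}\mu\sum_{s=1}^ts(s+1)\,\mathbb E\Delta(x_s)\le\frac{18G^2t(t+1)}{\mu^2}+\frac{108k^2G^4t}{\mu^4}.$$

The weights $s(s+1)$ sum to $t(t+1)(t+2)/3$. By g-convexity and induction, $\Delta(\bar x_t)$ is at most the corresponding weighted average of the $\Delta(x_s)$. ∎

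**Smooth convex optimization.** Projecting onto a ball somewhat larger than necessary removes curvature from the rate of gradient descent.

**Theorem 4.** *In class (C), let $x_1=o$ and $x_{s+1}=\Pi_{8D}\mathrm{Exp}_{x_s}(-\tilde g_s/L)$. Then*

$$\mathbb E\Delta(x_t)\le\frac{324LD^2}t+16\sigma D .$$

**Proof.** Write $g=\nabla f(x_s)$, $y=\mathrm{Exp}_{x_s}(-\tilde g/L)$, $x_+=x_{s+1}$ and $g_+=\nabla f(x_+)$. Both $d(y,x_+)$ and $d(x_s,x_+)$ are at most $\|\tilde g\|/L$. In particular $\|g_+\|\le\|g\|+\|\tilde g\|$.

If $y\ne x_+$, then $\mathrm{Log}_{x_+}y=-\frac{d(y,x_+)}{8D}\mathrm{Log}_{x_+}o$. Since $\langle g_+,\mathrm{Log}_{x_+}x^*\rangle\le0$, (G1) gives $\langle g_+,\mathrm{Log}_{x_+}o\rangle\le D\|g_+\|$. Thus, in all cases,

$$f(x_+)\le f(y)-\langle g_+,\mathrm{Log}_{x_+}y\rangle\le f(y)+\frac{\|\tilde g\|(\|g\|+\|\tilde g\|)}{8L}.$$

Smoothness gives $\mathbb Ef(y)\le f(x_s)-(\|g\|^2-\sigma^2)/(2L)$. Hence

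$$\mathbb Ef(x_+)\le f(x_s)-\frac{\|g\|^2-3\sigma^2}{4L}.$$

Put $e_s=\mathbb E\Delta(x_s)$, $M=324LD^2$ and $b=\sqrt{243}\,\sigma D$. From $\Delta(x_s)\le9D\|g\|$ and Jensen's inequality, $e_{s+1}\le e_s-(e_s^2-b^2)/M$.

Smoothness also gives $e_s\le M/8$, so we may assume $b\le M/2$. Then $u_s=(e_s-b)_+$ satisfies $u_{s+1}\le u_s-u_s^2/M$, and therefore $u_t\le M/t$. ∎

To accelerate, let $y_0$ be the $\lceil1024\xi\rceil$-th iterate of Theorem 4. Set $v_0=0$, $\eta=1/L$ and $A_0=64\xi\eta$. With $\tilde g_s$ a gradient estimate at $x_s$, iterate

$$\begin{aligned}
a_s&=\sqrt{\eta A_s/(4\xi)},&A_{s+1}&=A_s+a_s,&\theta_s&=\frac{\xi a_s}{A_s+\xi a_s},\\
x_s&=\mathrm{Exp}_{y_s}(\theta_sv_s),&u_s&=(1-\theta_s)\Gamma v_s,&w_s&=u_s-a_s\tilde g_s,\\
y_{s+1}&=\mathrm{Exp}_{x_s}(-\eta\tilde g_s),&v_{s+1}&=\Gamma(w_s+\eta\tilde g_s).
\end{aligned}\tag{2}$$

**Theorem 5.** *In class (C), let $\epsilon\le LD^2/\zeta$, and stop (2) at the first $t$ with $A_t\ge400D^2/\epsilon$. With suitable mini-batches, the method makes*

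$$O\Big(\sqrt{\zeta LD^2/\epsilon}+\zeta\sigma^2D^2/\epsilon^2\Big)$$

*queries, and $\Delta(y_t)\le\epsilon$ with probability at least $5/6$. If $\sigma=0$, it always succeeds and uses smoothness only on $B(x^*,80D)$.*

**Proof.** We have $4\eta\le a_s\le A_s/16$, so $\sqrt{A_{s+1}}-\sqrt{A_s}\ge\frac15\sqrt{\eta/\xi}$. As $\xi\le80\zeta$, it follows that $t=O(\sqrt{\zeta LD^2/\epsilon})$ and $A_t=O(D^2/\epsilon)$.

Average enough samples to reduce the variance to $(LD/(1024\xi))^2$ in the initial phase, and to $\sigma_1^2=LD^2/(tA_t)$ in (2). The two phases cost $O(\zeta+\zeta^3\sigma^2/(LD)^2)$ and $O(t+t^2\sigma^2/(L\epsilon))$ queries. Since $\zeta\le LD^2/\epsilon$, both costs are within the claimed bound.

Define nonnegative random variables

$$\begin{aligned}
U_s&=V(x_s,w_s)+\xi\eta\|w_s\|\|\tilde g_s\|+\tfrac\xi2\eta^2\|\tilde g_s\|^2,\\
Z_0&=A_0\Delta(y_0)+V(y_0,0),\qquad Z_{s+1}=A_{s+1}\Delta(y_{s+1})+U_s .
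\end{aligned}$$

Theorem 4 and $d(y_0,x^*)\le9D$ give $\mathbb EZ_0\le62D^2$.

Suppose $Z_s<400D^2$. Then $A_s\Delta(y_s)+V(y_s,v_s)\le Z_s$, by Lemma 2(2) if $s\ge1$. Drop the index $s$, and write $\ell=\mathrm{Log}_xx^*$ and $g=\nabla f(x)$. Expanding the potential gives

$$V(x,w)=V(x,u)+a\langle\tilde g,\ell-\xi u\rangle+\tfrac\xi2a^2\|\tilde g\|^2 .$$

Apply Lemma 2(1) to $V(x,u)$, and use $\|w\|\le\|v\|+a\|\tilde g\|$ and $\xi\eta\|v\|\|\tilde g\|\le\frac{\xi\theta}4\|v\|^2+\frac{\xi\eta^2}\theta\|\tilde g\|^2$. We obtain

$$U\le V(y,v)+a\langle\tilde g,\ell-\xi u\rangle+\Big[\tfrac\xi2(a+\eta)^2+\xi\eta^2+\tfrac{A\eta^2}a\Big]\|\tilde g\|^2 .$$

Because $a\ge4\eta$, the bracket is at most $\xi a^2+A\eta/4=A\eta/2$.

Next, $\mathrm{Log}_xy=-\frac{\xi a}Au$. The convexity inequalities at $x$, toward $y$ and toward $x^*$, therefore give

$$A_{s+1}\Delta(x)\le A\Delta(y)-a\langle g,\ell-\xi u\rangle .$$

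Smoothness gives $\mathbb E\Delta(y_{s+1})\le\Delta(x)-\frac\eta2(\|g\|^2-\sigma_1^2)$. Combining these bounds, conditionally on the past,

$$\mathbb EZ_{s+1}\le Z_s+A_{s+1}\eta\sigma_1^2 .$$

Stop $Z$ when it first reaches $400D^2$. At time $t$ the stopped process has mean at most $63D^2$. By Markov's inequality, $Z_t<400D^2$ with probability at least $5/6$, and then $\Delta(y_t)\le\epsilon$.

If $\sigma=0$, then $Z_s$ is nonincreasing and $d(x_s,x^*)\le40D$. Each gradient step has length at most $40D$, so it stays in $B(x^*,80D)$. The initial phase stays in $B(o,17D)$. ∎

For $\epsilon>LD^2/\zeta$, use Theorem 4 alone, with $O(LD^2/\epsilon)$ steps and batches of size $O(1+\sigma^2D^2/\epsilon^2)$. Together the two theorems give the upper bound in row (C).

**Smooth and strongly convex functions.** Restarting lets the curvature factor shrink along with the distance.

**Theorem 6.** *In class (D) with $\epsilon\le\mu D^2/8$, a deterministic method reaches error $\epsilon$ in*

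$$O\Big(\int_{\sqrt{\epsilon/\mu}}^D\sqrt{Q\min\{Q,\zeta(s)\}}\,\frac{ds}s\Big)\ \text{queries.}$$

**Proof.** Let $D_j=2^{-j}D$, and suppose we have a point within $D_j$ of $x^*$. Taking it as the center, Theorem 4 or 5 reaches error $\mu D_j^2/8$ in $O(\sqrt{Q\min\{Q,\zeta(D_j)\}})$ queries. By strong convexity, the result is within $D_{j+1}$ of $x^*$.

Repeat until $\mu D_j^2/8\le\epsilon$. Since $\zeta(2s)\le2\zeta(s)$, the sum of the costs is bounded by a constant times the integral. ∎

## 4 Lower Bounds

Rescaling the metric, we take $\kappa=-1$ until Theorem 12. We use the upper half-space $\mathbb H^{n+1}=\{(z,y):z\in\mathbb R^n,\ y>0\}$, with metric $(|dz|^2+dy^2)/y^2$ and $o=(0,1)$.

Approaching a point at distance $r$ from $o$ requires finding its $z$-coordinate to accuracy $e^{-\Omega(r)}$. The $\log(1/\text{accuracy})$ in a Euclidean lower bound then becomes a factor $\zeta(r)$. A geometric decay of $\sinh d(\cdot,x^*)$ also drives the construction of Criscitiello and Boumal (2023). Our new ingredient is an exact reduction from Euclidean problems, suggested by the g-convexity of heavy-tailed location-scale likelihoods (Auderset et al., 2005).

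### 4.1 Lifting Euclidean Functions

Along a unit-speed geodesic put $h=z'/y$ and $v=y'/y$. The geodesic equations read

$$|h|^2+v^2=1,\qquad h'=vh,\qquad v'=-|h|^2 .$$

In particular, $(\log y)''=-|h|^2$.

Call $\phi:\mathbb R^n\to[0,\infty)$ *$\alpha$-admissible* if it is convex and $\frac12$-Lipschitz, $\phi^2/2$ is $\alpha$-strongly convex, and $\phi(z^*)=0$ for some $z^*$. Define

$$\Phi_\tau(z,y)=\operatorname{arsinh}\sqrt{\tau^2+\phi(z)^2/y^2}.$$

**Lemma 7.** *Let $\phi$ be $\alpha$-admissible and $0\le\tau\le1$.*

1. *$\Phi_\tau$ is g-convex and $1$-Lipschitz.*
2. *If $\tau^2\ge\alpha$, then $\Phi_\tau+\frac\alpha{14\tau}\log y$ is g-convex.*
3. *If $\phi^2$ is a quadratic, then $\Phi_1$ is $C^\infty$ and $\nabla^2\Phi_1\preceq I$.*

**Proof.** For parts 1 and 2 we may assume that $\phi$ is smooth and positive. Indeed, if $\varrho$ is a mollifier, then $(\phi^2*\varrho)^{1/2}$ is an $L^2$-norm of translates of $\phi$. It inherits the convexity, Lipschitz and strong convexity properties, and the conclusions pass to pointwise limits.

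Put $q=\phi/y$, $S=\sqrt{\tau^2+q^2}$, $a=\langle\nabla\phi,h\rangle$ and $b=\phi\,\nabla^2\phi[h,h]$. Then $b\ge0$, $|a|\le|h|/2$ and $a^2+b\ge\alpha|h|^2$. The geodesic equations give $q'=a-vq$ and $q''=q+b/q$. Hence

$$S\sqrt{1+S^2}\;\Phi_\tau''=\frac{\tau^2}{S^2}q'^2+b+q^2\Big(1-\frac{q'^2}{1+S^2}\Big).\tag{3}$$

Two applications of Cauchy–Schwarz give

$$q'^2\le(1-\tfrac34|h|^2)(1+q^2),\qquad q'^2\le\tfrac14+q^2 .\tag{4}$$

So every term of (3) is nonnegative, and $|\Phi_\tau'|\le|q'|/\sqrt{1+S^2}\le1$. This proves part 1.

For part 2 we must show $\Phi_\tau''\ge\frac\alpha{14\tau}|h|^2$.

- If $q\ge\tau$, then $q^2\ge S^2/2$. The last term of (3) gives $\Phi_\tau''\ge\frac38\frac S{\sqrt{1+S^2}}|h|^2\ge\frac\tau4|h|^2$, which suffices.
- If $q\le\tau$, the second bound in (4) shows that the right side of (3) is at least $\frac12q'^2+b+\frac38q^2$. Since $a^2\le2q'^2+2q^2$, this is at least $\frac3{16}(a^2+b)\ge\frac3{16}\alpha|h|^2$. Also $S\sqrt{1+S^2}\le\sqrt6\,\tau$, and $16\sqrt6/3<14$.

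For part 3, the Lipschitz bound gives $b\le a^2+b\le\frac14$. With $\tau=1$ and $z\ne z^*$, the right side of (3) is then at most $\frac54+q^2\le S\sqrt{1+S^2}$. The bound extends to $z=z^*$ by continuity. ∎

We apply the lemma to two families of Euclidean functions, constructed in Appendices A and B. In each, $n$ depends on $t$ and the parameter, $|z^*|=1$, and the output $\hat z$ of any algorithm making $t$ queries satisfies

$$\Pr\big[\,|\hat z-z^*|\ge\tfrac17e^{-\omega t}\,\big]\ge\tfrac12 .\tag{5}$$

**Lemma 8.** *For $0<\alpha\le1/16$ there is a random $\alpha$-admissible $\phi$, with $\phi^2$ quadratic, such that (5) holds with $\omega=5\sqrt\alpha$. A query returns the value and gradient of $\phi^2$.*

**Lemma 9.** *For $0<\beta\le1/8$ there is a random $(\beta/24)^2$-admissible $\phi$ such that (5) holds with $\omega=32\beta^2$. A query may reveal the germ of $\phi$ at the queried point.*

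### 4.2 Lower Bound Analysis

Fix $r>0$. Replace $\phi(z)$ by $\tanh r\cdot\phi(z/\tanh r)$, which preserves admissibility and makes $|z^*|=\tanh r$. Put $y^*=1/\cosh r$ and $x^*=(z^*,y^*)$, so that $d(o,x^*)=r$.

**The smooth instance.** Take $\phi$ from Lemma 8, $\lambda=\alpha/28$ and $\psi(u)=\sqrt{1+u^2}-1$. Define

$$F_{\rm sm}=\Phi_1-\operatorname{arsinh}1+\lambda\psi(\log(y/y^*)).$$

Along geodesics, the last term has second derivative $\lambda(\psi''v^2-\psi'|h|^2)$. Here $|\psi'|\le1$, the function $\psi''\le1$ decreases in $|u|$, and $|\log(y/y^*)|\le d(x,x^*)$. So Lemma 7 gives

$$\lambda\psi''(d(x,x^*))\,I\preceq\nabla^2F_{\rm sm}\preceq2I,\qquad F_{\rm sm}(x)\ge\lambda\psi(d(x,x^*)).\tag{6}$$

The second bound follows by integrating the first from the minimizer $x^*$, where $F_{\rm sm}=0$. The function is also $2$-Lipschitz.

**The nonsmooth instance.** Take $\phi$ from Lemma 9, $\tau=\beta/24$ and $\lambda=\tau/28$. Define

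$$F_{\rm ns}=\Phi_\tau-\operatorname{arsinh}\tau+\Phi_0+\lambda|\log(y/y^*)| .$$

By Lemma 7, both $\Phi_\tau\pm\lambda\log y$ are g-convex. So $F_{\rm ns}$ is g-convex and $3$-Lipschitz, and it vanishes at $x^*$. Its oracle returns the subgradient of least norm.

Since $\phi\ge\tau|z-z^*|$, we have $\Phi_0\ge\tau\operatorname{arsinh}(|z-z^*|/y)\ge\frac\tau2d((z,y),(z^*,y))$. The triangle inequality gives

$$F_{\rm ns}(x)\ge\lambda\,d(x,x^*).\tag{7}$$

**The reduction.** A query to either function can be answered with one query to $\phi$. The distance from $x^*$ to the vertical line over $\hat z$ is $\operatorname{arsinh}(|\hat z-z^*|/y^*)$. By (5), with probability at least $1/2$, any output after $t$ queries satisfies

$$\sinh d(\hat x,x^*)\ge\tfrac17e^{-\omega t}\sinh r .\tag{8}$$

For a universal $c_0>0$, this yields

$$\omega t\le\zeta(r)/4\quad\Longrightarrow\quad d(\hat x,x^*)\ge c_0r .\tag{9}$$

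For $r\ge9$ we even get $d(\hat x,x^*)\ge r/2$, from $\sinh(r-a)\le e^{-a}\sinh r$. For $r\le9$, the right side of (8) is at least $cr$.

**Theorem 10.** *On hyperbolic space of curvature $\kappa$ and sufficiently large dimension, a randomized algorithm with an exact oracle and success probability $2/3$ needs at least the following numbers of queries:*

- *(A) $c\,\zeta G^2D^2/\epsilon^2$, if $\epsilon\le cGD$;*
- *(B) $c\,\zeta(\sqrt{\epsilon/\mu})\,G^2/(\mu\epsilon)$, if $\epsilon\le c\mu D^2$ and $\mu D\le cG$;*
- *(C) $c\sqrt{\zeta LD^2/\epsilon}$, if $\epsilon\le cLD^2/\zeta$;*
- *(D) $c\big(\sqrt{\zeta Q}+\sqrt Q\log(\mu D^2/\epsilon)\big)$, if $\epsilon\le c\mu D^2$ and $\zeta\le cQ$.*

**Proof.** In each case the hypotheses keep $\alpha$ or $\beta$ in the range of Lemma 8 or 9.

(A) Take $r=D$, $f=\frac G3F_{\rm ns}$ and $\lambda=6\epsilon/(c_0GD)$. By (7) and (9), success requires $t>\zeta/(4\omega)$. Here $\omega\asymp(\epsilon/GD)^2$.

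(C) We have $\psi(c_0r)\ge c_1r^2/\zeta(r)$ for a universal $c_1>0$. Take $r=D$, $f=\frac L2F_{\rm sm}$ and $\lambda=4\epsilon\zeta/(c_1LD^2)$. By (6) and (9), success requires $t>\zeta/(4\omega)$. Here $\omega\asymp\sqrt{\epsilon\zeta/(LD^2)}$.

For (B) and (D) we regularize. Suppose $f_0\ge0$, $f_0(x^*)=0$ and $f_0(\hat x)\ge2\mu r^2$. Then $f=f_0+\frac\mu2d^2(\cdot,o)$ has minimum at most $\mu r^2/2$. Its minimizer therefore lies in $B(o,r)$, and its error at $\hat x$ exceeds $\mu r^2$. The added term is known to the algorithm, so (9) still applies.

(B) Take $r=2\sqrt{\epsilon/\mu}$, $f_0=\frac G6F_{\rm ns}$ and $\lambda=12\mu r/(c_0G)$. Subgradients on $B(o,D)$ have norm at most $G/2+\mu D\le G$. Success requires $t>\zeta(r)/(4\omega)$, where $\omega\asymp\mu\epsilon/G^2$.

(D) Take $r=D$, $f_0=\frac L4F_{\rm sm}$ and $\lambda=8\zeta/(c_1Q)$. On $B(o,100D)$ the smoothness constant is at most $L/2+100\mu\zeta\le L$. Since $\omega\asymp\sqrt{\zeta/Q}$, we get $t\ge c\sqrt{\zeta Q}$.

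For the logarithmic term, take instead $r=\min\{D,1\}$, $\lambda=128/Q$ and

$$f=\tfrac L4\big(F_{\rm sm}+\lambda(d(\cdot,o)-1)_+^2\big).$$

The minimizer is still $x^*$. On $B(o,2)$, (6) gives $\nabla^2F_{\rm sm}\succeq\frac\lambda{32}I$. The added term is g-convex, has Hessian at least $2\lambda I$ outside $B(o,2)$, and has Hessian at most $200\lambda\zeta I$ on $B(o,100D)$. So $f$ is in class (D).

Success forces $d(\hat x,x^*)\le\sqrt{2\epsilon/\mu}$. By (8),

$$t\ge c\sqrt Q\,\big(\log(r\sqrt{\mu/\epsilon})-C\big).$$

Since $\log(D/r)\le\log\zeta$, combining this with $t\ge c\sqrt{\zeta Q}$ completes the proof. ∎

The noise term comes from ball packing, as in Hamilton and Moitra (2021).

**Theorem 11.** *On the hyperbolic plane, if $\epsilon\le cLD^2/\zeta$, class (C) requires at least $c\,\zeta\sigma^2D^2/\epsilon^2$ stochastic queries.*

**Proof.** Space $M=\lfloor2\sinh D/\sinh(D/8)\rfloor$ points $p$ equally on the circle $\partial B(o,D)$. Then $M\ge16$ and $\log M\ge c\zeta$. Neighbors at distance $d$ satisfy $\sinh(d/2)=\sinh D\sin(\pi/M)$, so $d\ge D/4$.

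Let $\lambda=131\epsilon/D$ and $f_p=\lambda\sqrt{\tanh^2D+d^2(\cdot,p)}$. This function is g-convex and $\lambda$-Lipschitz. By (G2) it is $(2\lambda\zeta/D)$-smooth, hence $L$-smooth. Its error exceeds $\epsilon$ at distance $D/8$ or more from $p$, so a successful output identifies $p$.

Choose $p$ uniformly, and add $\mathcal N(0,\frac{\sigma^2}2I)$ noise to each gradient. The conditional Kullback–Leibler divergence of each answer from pure noise is at most $\lambda^2/\sigma^2$. Fano's inequality gives $\frac23\log M\le t\lambda^2/\sigma^2+\log2$. ∎

Hyperbolic space cannot realize the regime $Q\ll\zeta$. Appendix C treats it with a product manifold.

**Theorem 12.** *Let $\Lambda=\min\{kD/Q,\ D\sqrt{\mu/\epsilon}\}$. If $Q\ge C$ and $\Lambda\ge C$, then class (D) requires at least $cQ\log\Lambda$ queries on some Hadamard manifold of curvature at least $\kappa$.*

**Proof of Theorem 1.** The upper bound in (A) is Theorem 10 of Zhang and Sra (2016), with projection onto $B(o,D)$. The other upper bounds are Theorems 3–6. Markov's inequality converts bounds in expectation into bounds in probability.

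The lower bounds in (A) and (B) are in Theorem 10. For (C), choose a curvature in $[\kappa,0)$ whose factor at distance $D$ is $\min\{\zeta,cLD^2/\epsilon\}$, and apply Theorems 10 and 11.

For (D), Theorem 10 suffices when $\zeta\le cQ$. Otherwise, split the integral at $s=Q/k$ to bound it by

$$O\big(Q+\sqrt Q\log(\mu D^2/\epsilon)+Q\log_+\Lambda\big).$$

Theorem 10, at the curvature whose factor is $cQ$, supplies the first two terms. Theorem 12 supplies the third, which is $O(Q)$ if $\Lambda<C$. ∎

## 5 Discussion

In the high-accuracy smooth regime, acceleration survives negative curvature at a cost of exactly $\sqrt\zeta$, up to constants. Under strong convexity this cost is paid once and does not multiply $\log(1/\epsilon)$. Letting $k\to\infty$ in Theorem 1 shows that, with no curvature bound, the unaccelerated complexities $LD^2/\epsilon$ and $Q\log(\mu D^2/\epsilon)$ are optimal.

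### 5.1 Future Directions

- The lower bounds for exact oracles use high dimension: $O(t^2)$ in Lemma 8, and more in Lemma 9. We do not determine the complexity in fixed dimension.
- For $\sigma>0$, Theorem 5 holds with constant probability. We have not proved the same rate in expectation for a fixed query budget.
- The lower bounds cover the worst manifold with a given curvature bound. Particular spaces, such as positive definite matrices of a fixed size, may admit faster methods.

## Appendix A. Proof of Lemma 8

The proof combines the Chebyshev argument of Nemirovski and Yudin (1983) with the block Krylov reduction of Chewi et al. (2023). Dereziński et al. (2026) use that reduction for linear systems. We prove the form we need.

**The instance.** Let $\ell_0,\dots,\ell_{t+1}$ be the extreme points of the Chebyshev polynomial $T_{t+1}$, transferred to $[\alpha,1/4]$. Let $L_j$ be their Lagrange polynomials. The signs of the $L_j(0)$ alternate, so

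$$K:=\sum_j|L_j(0)|=T_{t+1}\Big(\frac{1+4\alpha}{1-4\alpha}\Big)\le\Big(\frac{1+2\sqrt\alpha}{1-2\sqrt\alpha}\Big)^{t+1}\le e^{5\sqrt\alpha(t+1)} .$$

Put $\pi_j=|L_j(0)|/K$ and $m=2t+4$. On $\bigoplus_j\mathbb R^m$ let $A_0=\bigoplus_j\ell_jI$ and $z_0=\bigoplus_j\sqrt{\pi_j}\,e$, where $e$ is a fixed unit vector. For a Haar-random orthogonal matrix $U$, set

$$A=U^\top A_0U,\qquad z^*=U^\top z_0,\qquad \phi(z)^2=\langle z-z^*,A(z-z^*)\rangle .$$

Reveal $Az^*$ for free. Since $\langle z^*,Az^*\rangle$ is deterministic, $Az$ then determines the answer to a query $z$.

**Sampling $U$ gradually.** Let $\gamma_1,\gamma_2,\dots$ be independent standard Gaussian vectors. Let $\mathcal W_i$ be the direct sum, over the blocks, of the spans of the corresponding blocks of $\gamma_1,\dots,\gamma_i$. It is $A_0$-invariant. Put

$$\mathcal V_i=\operatorname{span}\{A_0z_0,\dots,A_0^{i+1}z_0\}+\mathcal W_i .$$

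We maintain that after $i$ queries $U^\top$ has been sampled on $\mathcal V_i$, and is conditionally Haar distributed on the orthogonal complement.

Given the next query $z$, let $z_\perp$ be its component orthogonal to $U^\top\mathcal V_i$. If $z_\perp\ne0$, the direction of $Uz_\perp$ is conditionally uniform in $\mathcal V_i^\perp$. We may therefore generate it by projecting $\gamma_{i+1}$ onto $\mathcal V_i^\perp$.

In either case $Uz\in\mathcal V_i+\mathbb R\gamma_{i+1}$, and so $A_0Uz\in\mathcal V_{i+1}$. Sampling $U^\top$ on the rest of $\mathcal V_{i+1}$ determines $Az$ and restores the invariant.

**The output.** The same step applied to $\hat z$ gives $U\hat z\in\mathcal V_t+\mathbb R\gamma_{t+1}$. Thus $z_0-U\hat z\in p(A_0)z_0+\mathcal W_{t+1}$ for a polynomial $p$ with $p(0)=1$ and degree at most $t+1$.

Let $\delta_j$ be the distance from $e$ to the $j$-th block of $\mathcal W_{t+1}$. Then $|\hat z-z^*|^2\ge\sum_j\pi_jp(\ell_j)^2\delta_j^2$. By Lagrange interpolation and Cauchy–Schwarz,

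$$1=p(0)\le K\sum_j\pi_j|p(\ell_j)|\le K\,|\hat z-z^*|\Big(\sum_j\pi_j\delta_j^{-2}\Big)^{1/2}.$$

Each $\delta_j^2$ has the $\mathrm{Beta}(\frac{m-t-1}2,\frac{t+1}2)$ distribution, so $\mathbb E\delta_j^{-2}=\frac{m-2}{m-t-3}=2$. With probability at least $1/2$ the last sum is at most $4$. In that event $|\hat z-z^*|\ge\frac1{2K}\ge\frac17e^{-5\sqrt\alpha t}$. ∎

## Appendix B. Proof of Lemma 9

**The instance.** Let $m=t+1$ and $\rho_j=(1+64\beta^2)^{-j/2}$. Let $u_1,\dots,u_{m+1}$ be a uniformly random orthonormal family in $\mathbb R^n$. Set

$$z_j^*=8\beta\sum_{i\le j}\rho_iu_i,\qquad z^*=z_m^*+\rho_mu_{m+1}.$$

Then $|z^*|=1$ and $|z^*-z_j^*|=\rho_j$. Write $e_i=\langle z,u_i\rangle-8\beta\rho_i$ and $\bar e=\max_{i\le m}|e_i|$. For $1\le j\le m$ define

$$\begin{aligned}
\phi_0&=\big(\bar e^2+\beta^2|z-z^*|^2\big)^{1/2},\\
N_j&=\big(\bar e^2+e_j^2+\beta^2|z-z_j^*|^2+\beta^2\rho_j^2\big)^{1/2},\\
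\phi_j&=N_j+\tfrac12|e_j|-3\beta\rho_j .
\end{aligned}$$

Let $\tilde\phi=\max\{3|z|-6,\phi_0,\dots,\phi_m\}$ and $\phi=\tilde\phi/6$.

Each $\phi_j$ is convex, $2$-Lipschitz and nonpositive at $z^*$. So $\phi$ is convex, nonnegative, $\frac12$-Lipschitz and zero at $z^*$. Moreover $\tilde\phi=3|z|-6$ for $|z|>8$.

**Admissibility.** The function $\tilde\phi^2$ is convex, and it is piecewise analytic along lines. It thus suffices to show $(\tilde\phi^2/2)''\ge\beta^2/16$ on each piece of a unit-speed line.

This is clear where $\phi_0$ attains the maximum. Where $3|z|-6$ attains it, we have $|z|\ge2$ and $\tilde\phi\ge\beta|z|/2$. The Hessian of $\tilde\phi^2/2$ is then at least $\frac32\beta I$.

Suppose $\phi_j$ attains the maximum, with $j\ge1$. The triangle inequality gives $N_j\le\sqrt2(\phi_0+\beta\rho_j)$. Together with $|e_j|\le\phi_0\le\phi_j$, this yields $3\beta\rho_j\le2\phi_0$, and hence $N_j\le3\phi_j$.

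On the piece, $N_j$ is the norm of an affine vector function. Its speed $w$ satisfies $w\ge\max\{\beta,|e_j'|\}$ and $N_j'^2+N_jN_j''=w^2$.

- If $|N_j'|\ge3w/4$, then $\phi_j'^2\ge w^2/16$.
- Otherwise, $\phi_j\phi_j''\ge\frac13N_jN_j''\ge\frac7{48}w^2$.

So $\phi$ is $(\beta/24)^2$-admissible.

**Hiding.** Suppose $z$ is orthogonal to $u_j,\dots,u_{m+1}$. For $j\le l\le m$ we then have

$$|e_l|=8\beta\rho_l,\qquad \phi_l=\sqrt{\phi_0^2+64\beta^2\rho_l^2}+\beta\rho_l .$$

Thus $|e_j|$ exceeds each later $|e_l|$, and $\phi_j$ exceeds $\phi_0$ and each later $\phi_l$. The margins are bounded below in terms of $\beta$ and $m$ alone.

Let $\phi^{(j)}$ be obtained from $\phi$ by deleting $\phi_0$ and all $\phi_l$ and $e_l$ with $l>j$. It depends only on $u_1,\dots,u_j$. By the Lipschitz bounds, there is $\delta=\delta(\beta,m)\in(0,\rho_m/2]$ such that $\phi=\phi^{(j)}$ near $z$ whenever

$$|z|>8\qquad\text{or}\qquad|\langle z,u_i\rangle|\le\delta\ \text{ for all }i\ge j.\tag{10}$$

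We finish with the random rotation argument of Woodworth and Srebro (2016). Run the algorithm with its $j$-th query $z_j$ answered by $\phi^{(j)}$, and call its output $z_m$. Then $z_j$ depends only on the random seed and $u_1,\dots,u_{j-1}$. Conditionally on these, $\mathbb E\langle z_j,u_i\rangle^2\le|z_j|^2/(n-m)$ for $i\ge j$.

For large $n$, a union bound shows that every $z_j$ satisfies (10) with probability at least $1/2$. On this event the run coincides with the true run, and $|z_m-z^*|\ge\rho_m/2\ge\frac17e^{-32\beta^2t}$. ∎

## Appendix C. Proof of Theorem 12

We chain independent hard problems at geometrically decreasing scales, so that each must be solved before the next becomes visible.

**One block.** Let $r\ge9$ and $T=\lfloor r/5\rfloor$. Take $F=F_{\rm sm}$ with $\alpha=1/16$, built for $T$ queries. Put $K=15/\lambda$ and $W=\frac12d^2(\cdot,o)$. Let $m$ be a smooth convex function with $m=0$ on $(-\infty,0]$ and $m'=1$ on $[1,\infty)$. Define

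$$E=r^2\,m\Big(\frac{KrF-W/2}{r^2}\Big),\qquad P=W+E .$$

Since $F$ is $2$-Lipschitz, $E$ is supported in the interior of $B(o,R)$, where $R=10Kr$. On this ball, $0\le E\le Cr^2$ and $\|\nabla E\|\le Cr$. Also

$$\nabla^2P=(1-\tfrac{m'}2)\nabla^2W+m'Kr\nabla^2F+\tfrac{m''}{r^2}(Kr\nabla F-\tfrac12\nabla W)^{\otimes2},$$

so $\frac12I\preceq\nabla^2P\preceq CrI$ there.

We have $P(x^*)=r^2/2$. If $d(x,x^*)\ge r/2$, then (6) gives $P\ge KrF-r^2\ge4r^2$. By (9), an algorithm finds a point with $P\le3r^2$ among $T$ queries with probability at most $1/2$.

Now change the metric outside $B(o,R)$. In polar coordinates use $d\rho^2+w(\rho)^2g_{S^n}$, where $w''=\chi_0w$, $w(0)=0$ and $w'(0)=1$. Here $\chi_0$ is a smooth cutoff decreasing from $1$ to $0$ on $[R,R+1]$.

We have $1\le w'^2\le1+w^2$. So the radial curvature $-w''/w$ and the tangential curvature $(1-w'^2)/w^2$ lie in $[-1,0]$. Since $w$ is affine beyond $R+1$, we have $\rho w'/w\le R+2$ everywhere. The bounds $\frac12I\preceq\nabla^2W,\nabla^2P\preceq CrI$ therefore hold globally.

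Finally, divide the metric and all three functions by $r^2$. We obtain a Hadamard manifold $\mathcal N$ of curvature at least $-r^2$. The Hessian bounds are unchanged, $0\le E\le C$, $\|\nabla E\|\le C$, and $\min P\le1$. On $\{P\le3\}$ we also have $\|\nabla P\|\le C$.

**The chain.** Let $\theta>0$ be a small universal constant. Give $\mathcal N^J$ the product metric with the $j$-th factor's metric multiplied by $\theta^{2j}$, for $0\le j<J$. This is a Hadamard manifold of curvature at least $-r^2\theta^{-2J}$.

Take independent blocks $P_j=W+E_j$, and a smooth cutoff $\chi$ decreasing from $1$ to $0$ on $[2,3]$. Define

$$f(x)=\sum_j\theta^{2j}\big(W(x_j)+X_jE_j(x_j)\big),\qquad X_j=\prod_{i<j}\chi(P_i(x_i)).$$

Consider a geodesic whose $j$-th component has speed $v_j$ in $\mathcal N$. Put $a_j=\theta^jv_j$, so that its squared speed is $\sum_ja_j^2$. The terms of $f''$ that differentiate $x_j$ twice are

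$$\theta^{2j}\big((1-X_j)W''+X_jP_j''\big)+X_jS_j\,(\chi\circ P_j)'',$$

where $0\le S_j\le C\theta^{2j+2}$ collects the later blocks. We have $|(\chi\circ P_j)''|\le C(P_j''+v_j^2)\le3CP_j''$. For small $\theta$, these terms therefore lie between $a_j^2/4$ and $Cra_j^2$.

The mixed term for $i<j$ has absolute value at most $C\theta^{2j}v_iv_j=C\theta^{j-i}a_ia_j$. All mixed terms together contribute at most $C\theta\sum_ja_j^2$ in absolute value. Hence, for small $\theta$, the function $f$ is $\frac18$-strongly g-convex and $C_1r$-smooth, with $C_1\ge1$ universal.

Suppose $P_j(x_j)\ge2$ for some $j$, and take the first such $j$. Replacing each $x_l$ with $l\ge j$ by a minimizer of $P_l$ lowers $f$ by at least

$$\theta^{2j}\Big(2-\frac1{1-\theta^2}\Big)\ge\tfrac12\theta^{2J}.$$

So every point with error below $\theta^{2J}/2$ has all $P_j<2$. In particular, the minimizer is within distance $3$ of $(o,\dots,o)$.

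**Counting queries.** Count the output as query $t+1$. Let $s_j$ be the first query at which $P_0,\dots,P_j$ are all at most $3$, and let $s_{-1}=1$. Call stage $j$ *fast* if $s_j<\infty$ and $s_j-s_{j-1}<T$.

Answers before query $s_j$ do not depend on any $P_l$ with $l>j$. Conditioning on the random seed and $P_0,\dots,P_{j-1}$, stage $j$ is therefore an algorithm for the fresh block $P_j$. It is fast with probability at most $1/2$.

If $t<TJ/5$, success requires more than $4J/5$ fast stages. By Markov's inequality this has probability at most $5/8<2/3$.

**Parameters.** Choose $r=Q/(8C_1)$, and let $J$ be the largest integer with $\theta^{-J}\le\Lambda/2$. Rescale the metric and $f$ so that the radius $3$ becomes $D$ and the strong convexity constant $\frac18$ becomes $\mu$.

The smoothness constant becomes $L$. The curvature is at least $-(3r\theta^{-J}/D)^2\ge\kappa$. The error threshold becomes $\frac49\theta^{2J}\mu D^2>\epsilon$. Thus $t\ge TJ/5\ge cQ\log\Lambda$. ∎
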